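\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{example}[definition]{Example}
\newtheorem{theorem}[definition]{Theorem}
\newenvironment{proof}{\par\medskip\noindent{\bf Proof}\ \ }{\hfill$\Box$\par\medskip}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\nm}{nm}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Involutive Bases and the Failure of\\ Stanley's Conjecture for Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In generic coordinates, a homogeneous ideal of projective dimension $p$ has an
involutive basis whose elements have at most $p$ non-multiplicative variables.
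Stanley's conjecture for monomial ideals asserts that a decomposition into
cones of the same quality exists in the given coordinates. We disprove it by an
explicit ideal of projective dimension two. We then show that it is not even
true up to a constant factor. There is a $\gamma>1$ such that, for all large
$p$, some squarefree monomial ideal of projective dimension less than $p$
requires $p^\gamma$ non-multiplicative variables in every cone decomposition,
and hence for every involutive division. The same bound holds for
Cohen--Macaulay quotients of codimension $p$, which refutes Katth\"an's
conjecture that Stanley depth is at least depth minus one. It also gives a
superlinear gap between the collapsibility and the Leray number of simplicial
complexes. Finally, we disprove Herzog's conjecture that the Stanley depth of
an ideal is at least that of its quotient ring. All results hold over every
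field.
\end{abstract}

\section{Introduction}
\noindent
Since the work of Janet~\cite{Janet} on partial differential equations, the
involutive method has rested on one combinatorial device. The monomials of an
ideal, and those outside it, are split into finitely many disjoint cones. Each
cone consists of the products of one monomial with arbitrary monomials in its
multiplicative variables. Gerdt and Blinkov~\cite{GB} axiomatized the rules
which produce such splittings and called them involutive divisions. This made
it possible to ask how good a division can be.

The standard of comparison is Pommaret division. For a homogeneous ideal $I$
with a finite Pommaret basis in the degree-reverse-lexicographical ordering,
the largest number of non-multiplicative variables of a basis element is the
projective dimension $\pd I$; see Seiler~\cite{Seiler}. But Pommaret division
is not noetherian, and a finite basis may exist only after a linear change of
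variables. Janet division needs no such change, but it may use many more
non-multiplicative variables. One would like to have both advantages at once.

For a monomial ideal $I\subset R=K[x_1,\ldots,x_n]$ this wish leads to a
conjecture of Stanley~\cite{Stanley}. Let $\nm(I)$ be the least $k$ such that
$I$ splits into cones with at most $k$ non-multiplicative variables each, and
define $\nm(R/I)$ in the same way. The Stanley depth is $\sdepth=n-\nm$, while
$\depth=n-\pd$. The conjecture says that $\sdepth\geq\depth$, that is,
$\nm\leq\pd$. Apel~\cite{Apel}, who came to the problem from involutive bases,
proved it for several classes of ideals and quotients. Herzog, Vladoiu and
Zheng~\cite{HVZ} reduced the computation of Stanley depth to partitions of
finite posets into intervals.

Duval, Goeckner, Klivans and Martin~\cite{DGKM} disproved the conjecture for
quotients by a Cohen--Macaulay ring with $\sdepth R/I=\depth R/I-1$. Their
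example left three statements standing:
\begin{eqnarray}
\sdepth I&\geq&\depth I\,, \label{S}\\
\sdepth R/I&\geq&\depth R/I-1\,, \label{K}\\
\sdepth I&\geq&\sdepth R/I\,. \label{H}
\end{eqnarray}
The first is Stanley's conjecture for ideals, which is the case that concerns
involutive bases. The second was conjectured by Katth\"an, who derived both
(\ref{S}) and (\ref{K}) from a conjecture on Betti posets~\cite{Katthan}. The
third was conjectured by Herzog~\cite{Herzog}. We know of no earlier
counterexample to any of them.

We show here that all three are false. After translating the problem into the
language of monotone Boolean functions (Sect.3), we give an explicit ideal with
$\pd I=2$ and $\nm(I)\geq3$ (Sect.4). Then we introduce a lower bound for $\nm$
which is multiplied, with arbitrarily small loss, when functions are composed
(Sect.5). It yields the main result (Sect.6, Theorem~\ref{main}): there is a
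$\gamma>1$ such that for every large $p$ some squarefree monomial ideal
satisfies
$$\pd R/I\leq p\,,\qquad \nm(I)\geq p^\gamma\,,\qquad \nm(R/I)\geq p^\gamma\,.$$
Thus no inequality $\nm\leq a\cdot\pd+b$ holds, either for ideals or for
quotients. In particular, no involutive division comes within a constant
factor of what Pommaret division achieves in generic coordinates. It also
follows that a $p$-Leray complex need not be $d$-collapsible for any
$d<p^\gamma$. The best earlier gap known to us is the factor $3/2$ of
Matou\v{s}ek and Tancer~\cite{MT}. The same method shows that (\ref{H}) fails
by an amount linear in $n$ (Sect.7). In the opposite direction, a splitting
algorithm in the style of Janet shows that Stanley's inequality is true up to a
factor logarithmic in the number of generators (Sect.8).

Several ingredients are borrowed. The six-vertex relative complex of
Example~\ref{gadget}, and the idea of gluing more copies of it than a partition
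can repair, are from~\cite{DGKM}. Iterated composition is a standard way to
enlarge a gap between complexity measures of Boolean functions~\cite{NW}.
Partitions into subcubes have been studied in this way by
G\"o\"os~\cite{Goos} and by G\"o\"os and Jayram~\cite{GJ}. Our lower bound is
of the same type as the corruption bound with an auxiliary distribution
in~\cite{CR}, and Proposition~\ref{lift} is a variant of the block composition
of dual witnesses in~\cite{SZ}. To apply these ideas to free resolutions we
need the functions to stay monotone and the losses to stay negligible. This is
the purpose of Theorem~\ref{threshold}.

\section{Preliminaries}
\noindent
Let $R=K[x_1,\ldots,x_n]$, where $K$ is any field. We identify a subset
$\sigma$ of $[n]=\{1,\ldots,n\}$ with its indicator vector in $\{0,1\}^n$, and
abbreviate $\{1,3,6\}$ to $136$. The following notation is used throughout.
\begin{itemize}
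\item $x^\sigma$ is the product of the $x_i$ with $i\in\sigma$.
\item $C=[\sigma,\tau]=\{\rho\mid\sigma\subseteq\rho\subseteq\tau\}$ is the
 {\em interval}, or subcube, with {\em bottom} $\sigma$ and {\em top}
 $\tau\supseteq\sigma$.
\item $|C|_0=n-|\tau|$ is the number of coordinates fixed to $0$ on $C$.
\item $|C|=|\sigma|+n-|\tau|$ is the number of all coordinates fixed on $C$.
\item $P^*=\{[n]\setminus\sigma\mid\sigma\in P\}$ for $P\subseteq\{0,1\}^n$.
 Thus $|[\sigma,\tau]^*|_0=|\sigma|$.
\item $I(U)$, for an upper set $U\subseteq\{0,1\}^n$, is the ideal spanned by
 the monomials whose support lies in $U$.
\item $M(P)=I(U)/I(U')$ if $P=U\setminus U'$ for upper sets $U'\subseteq U$.
 Such a set $P$ is called {\em convex}. The module depends only on $P$.
\item $I_f=I(f^{-1}(1))$ for a monotone function $f:\{0,1\}^n\to\{0,1\}$.
\item $F\circ g$ is the function $F(g(z_1),\ldots,g(z_n))$ of $n$ disjoint
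 {\em blocks} of variables $z_1,\ldots,z_n$.
\item $\Maj_\ell$ is the majority function of an odd number $\ell$ of variables.
\end{itemize}
A {\em complex} is a lower set in $\{0,1\}^n$. A {\em measure} is a
non-negative function on the cube. For any real function $w$ on the cube we put
$w(P)=\sum_{y\in P}w(y)$ and $\|w\|=\sum_y|w(y)|$.

\section{Cones, Intervals and Resolutions}

\begin{definition}{\em Let $M=I/J$ for monomial ideals $J\subseteq I$. A
{\em cone decomposition} of $M$ is a partition of the monomials in
$I\setminus J$ into finitely many {\em cones}, each consisting of the monomials
of a space $uK[Z]$, where $u$ is a monomial and $Z$ is a set of variables. The
variables outside $Z$ are {\em non-multiplicative} for the cone. We denote by
$\nm(M)$ the least $k$ for which there is a cone decomposition with at most $k$
non-multiplicative variables for every cone.}
\end{definition}
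For any involutive division and any admissible ordering, the involutive cones
of the leading monomials of an involutive basis form a cone decomposition of
the leading ideal~\cite{GB}. Hence every involutive basis of a monomial ideal
$I$ has an element with at least $\nm(I)$ non-multiplicative variables.

The next fact is well known; compare~\cite{HVZ}.

\begin{proposition}\label{intervals}
For a convex set $P$, the number $\nm(M(P))$ is the least $k$ such that $P$ has
a partition into intervals $C$ with $|C|_0\leq k$.
\end{proposition}
\begin{proof}
The monomials with support in $[\sigma,\tau]$ form the cone
$x^\sigma K[x_i\mid i\in\tau]$. So a partition into intervals gives a cone
decomposition. Conversely, the squarefree monomials of a cone, if there are
any, form an interval, and every coordinate fixed to $0$ on this interval is
non-multiplicative for the cone.
\end{proof}

Projective dimension does not behave well under composition of functions, so we
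bound it by a larger invariant which does.

\begin{definition}{\em For a finitely generated graded module $M$, let $b(M)$
be the largest degree of a generator in its minimal free resolution, with
$b(0)=0$. We write $b(P)=b(M(P))$ and $b(f)=b(I_f)$.}
\end{definition}

\begin{proposition}\label{b}
Let $P,P'$ be convex sets, with $P\subseteq\{0,1\}^n$.
\begin{enumerate}
\item[(i)] In a short exact sequence of graded modules, the value of $b$ on any
 one term is at most the maximum of its values on the other two.
\item[(ii)] $b(P\times P')\leq b(P)+b(P')$.
\item[(iii)] For an interval $C$ we have $b(C)=|C|$ and $\pd M(C)=|C|_0$.
\item[(iv)] $\pd M(P)\leq b(P)\leq n$. Also $\pd R/I_f\leq b(f)$ for monotone $f$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) follows from the long exact sequence of $\Tor(-,K)$. For (ii), tensor
the two resolutions over $K$. In (iii) the resolution is a shifted Koszul
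complex. For (iv), the generators in step $i$ of the minimal resolution have
degree at least $i$. By the Taylor resolution, all multidegrees in the minimal
resolution of a squarefree monomial ideal are squarefree. Now apply (i) to
$I(U)/I(U')$ and to $R/I_f$.
\end{proof}

\begin{proposition}\label{bcomp}
For non-constant monotone functions $F$ and $g$ we have
$b(F\circ g)\leq b(F)\,b(g)$.
\end{proposition}
\begin{proof}
The terms of the minimal multigraded resolution of $I_F$ are direct sums of
principal ideals $x^\sigma R$ with $|\sigma|\leq b(F)$. The components of the
differentials and of the augmentation are scalar multiples of inclusions.

Let $J_i$ be the ideal generated by the copy of $I_g$ in block $i$. Replace
each $x^\sigma R$ by $J_\sigma=\bigcap_{i\in\sigma}J_i$, replace $I_F$ by
$I_{F\circ g}$, and keep the scalars. For a monomial $u$ in the new variables
put $\tau=\{i\mid u\in J_i\}$. Then $u\in J_\sigma$ if and only if
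$\sigma\subseteq\tau$, and $u\in I_{F\circ g}$ if and only if $F(\tau)=1$. So
the new sequence in the multidegree of $u$ coincides with the old one in the
multidegree of $x^\tau$. It is therefore exact.

By Proposition~\ref{b}(ii), $b(J_\sigma)\leq|\sigma|\,b(g)$. Splitting the new
sequence into short exact ones and applying Proposition~\ref{b}(i) gives the
result.
\end{proof}

\section{An Ideal of Projective Dimension Two}

\begin{example}\label{gadget}{\em (From~\cite{DGKM}, with the vertices renamed.)
Consider the complexes $A\subset X$ on six vertices with facets
$$A:\ 123,\ 234,\ 345,\ 456\,;\qquad X:\ 1346,\ 2346,\ 1236,\ 1456,\ 1345\,.$$
Put $Q=X\setminus A$. The minimal elements of $Q$ are the five edges
\begin{equation}
14,\quad 15,\quad 16,\quad 26,\quad 36\,. \label{edges}
\end{equation}}
\end{example}

\begin{proposition}\label{Qalg}
The invariant $b$ is at most $4$ on each of $A$, $Q$ and $\{0,1\}^6\setminus X$.
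Moreover, $\pd M(Q^*)\leq2$.
\end{proposition}
\begin{proof}
We have the partitions
\begin{eqnarray*}
A&=&[\emptyset,123]\cup[4,234]\cup[5,345]\cup[6,456]\,,\\
X&=&[\emptyset,1346]\cup[2,2346]\cup[12,1236]\cup[5,1456]\cup[35,1345]\,.
\end{eqnarray*}
In each line every initial union is a complex. Hence $M(A)$ and $M(X)$ have
filtrations with factors $M(C)$, and $M(A^*)$ and $M(X^*)$ have filtrations
with factors $M(C^*)$, where $C$ runs over the listed intervals. It follows that
$b(A),b(X)\leq4$, $\pd M(A^*)\leq1$ and $\pd M(X^*)\leq2$. The claims now follow
from the exact sequences
$$0\to M(Q)\to M(X)\to M(A)\to0\,,\qquad 0\to M(A^*)\to M(X^*)\to M(Q^*)\to0$$
and from $M(X)=R/I(\{0,1\}^6\setminus X)$.
\end{proof}

We need two forms of the fact that $Q$ is difficult to partition.

\begin{proposition}\label{Qcomb}
\begin{enumerate}
\item[(i)] Every partition of $Q$ into intervals has a bottom with at least
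 three elements.
\item[(ii)] Let $\mu'$ give weight $1/3$ to each of $246$, $346$, $126$, and let
 $\nu'$ give weight $1/6$ to each of $246$, $346$, $126$, $236$, $136$. Then
 $2^{4-|C|}\mu'(C)\leq\nu'(C)$ for every interval $C\subseteq Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Suppose that all bottoms are among the edges (\ref{edges}). Each facet of
$X$ is the top of its own interval. The interval of $2346$ has bottom $26$ or
$36$, and so contains $236$. This forces the interval of $1236$ to have bottom
$16$. The interval of $1345$ has bottom $14$ or $15$, and so contains $145$.
This forces the interval of $1456$ to have bottom $16$ as well, a contradiction.

(ii) If $|C|\geq5$, use $\mu'/2\leq\nu'$. Otherwise $|C|=4$, and $C$ runs from an
edge (\ref{edges}) to a facet. The intervals of this kind with $\mu'(C)>0$ are
$$[26,2346],\quad[36,2346],\quad[36,1346],\quad[16,1236],\quad[26,1236]\,.$$
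Each contains exactly one of $246,346,126$ and exactly one of $236,136$. Hence
$\mu'(C)=\nu'(C)=1/3$.
\end{proof}

Copies of $X$ cannot all be glued along the same $A$, because $A$ contains every
vertex of $X$. We instead let different vertices be shared by different
families of copies.

\begin{theorem}\label{pd2}
There is a squarefree monomial ideal $I$ in $240$ variables such that, over
every field, $\pd I=2$ and $\nm(I)\geq3$. Thus $\sdepth I<\depth I$. No
monomial ideal with $\pd I\leq1$ violates (\ref{S}).
\end{theorem}
\begin{proof}
Let $i,j,k$ run over $[10]$, and take the $240$ vertices
$$1_{ij},\quad 2_j,\quad 3_j,\quad 4_k,\quad 5_k,\quad 6_{ik}\,.$$
For each triple $(i,j,k)$ let $A_{ijk}$, $X_{ijk}$, $Q_{ijk}$ be the copies of
$A$, $X$, $Q$ on the six vertices displayed. Put
$$B=\bigcup A_{ijk}\,,\qquad \Delta=\bigcup X_{ijk}\,,\qquad I=I(\Delta^*)\,.$$
Forgetting indices maps $B$ to $A$, so no $Q_{ijk}$ meets $B$. The two ends of
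each edge (\ref{edges}) together carry all three indices. Therefore the $1000$
sets $Q_{ijk}$ are disjoint, and a face of $\Delta$ which contains an element of
$Q_{ijk}$ itself belongs to $Q_{ijk}$.

We first bound $\pd I$. Build $B$ by adding the empty face, then the vertices,
then the edges of types $13,23,34,45,46$, and then the intervals of types
$$[12,123],\quad[24,234],\quad[35,345],\quad[56,456]\,.$$
These intervals are disjoint, since an edge of type $12$, $24$, $35$ or $56$
lies in only one triangle of $B$. Then add the sets $Q_{ijk}$ one at a time.
Every stage is a complex, so we obtain a filtration of $I$. The factors coming
from $B$ have projective dimension at most $2$, because their bottoms have at
most two elements. Each factor $M(Q_{ijk}^*)$ is the tensor product of $M(Q^*)$
with a free module in the remaining variables. By Proposition~\ref{Qalg},
$\pd I\leq2$.

Suppose that $\nm(I)\leq2$. By Proposition~\ref{intervals}, $\Delta$ has a
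partition into intervals whose bottoms have at most two elements. An interval
which meets $B$ has its bottom in $B$. Since $B$ has $240$ vertices and $720$
edges, at most $1+240+720=961$ intervals meet $B$. Each of them meets at most
one $Q_{ijk}$, namely the one containing its top. So some $Q_{ijk}$ is met by
none of them. Every interval meeting this $Q_{ijk}$ is then contained in it,
contrary to Proposition~\ref{Qcomb}(i).

It remains to prove the last assertion, which also shows that $\pd I=2$ above.
Principal ideals are single cones. Let an ideal have a multigraded free
resolution of length one. A non-zero maximal minor of its matrix assigns to the
relations distinct generators, in such a way that the multidegree $v$ of each
relation is divisible by its generator $u$. The multigraded Hilbert series of
the ideal is then the sum of those of the modules $uR/vR$ and of one principal
ideal. Its coefficients are $0$ or $1$, so the corresponding sets of monomials
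partition the ideal. Passing from $u$ to $v$ one variable at a time splits
$uR/vR$ into cones with one non-multiplicative variable each.
\end{proof}

\section{Hard Monotone Functions}
\noindent
In this section {\em cost} means either of the two functions $|C|$ and $|C|_0$.
An interval in a product of cubes is a product of intervals, and its cost is the
sum of their costs.

\begin{definition}\label{hard}{\em A monotone function $f$ is
{\em $(c,\eps)$-hard} for a given cost if there are probability measures
$\mu_0,\mu_1$, concentrated on $f^{-1}(0)$ and $f^{-1}(1)$ respectively, and a
measure $\nu$ with $\|\nu\|\leq\eps$, such that
$$|\mu_1(C)-\mu_0(C)|\leq\nu(C)\qquad\mbox{for every interval $C$ with }\cost(C)<c\,.$$}
\end{definition}

\begin{proposition}\label{lower}
If $f$ is $(c,\eps)$-hard for $|\cdot|_0$ and $\eps<1$, then $\nm(I_f)\geq c$ and
$\nm(R/I_f)\geq c$.
\end{proposition}
\begin{proof}
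Otherwise $f^{-1}(1)$ or $f^{-1}(0)$ has a partition into intervals of cost less
than $c$. Summing the inequality of Definition~\ref{hard} over this partition
gives $1\leq\eps$.
\end{proof}

A hard function can take the place of a variable, since an interval which pays
less than $c$ in a block is almost independent of the value of that block.

\begin{proposition}\label{lift}
Let $g$ be $(c,\eps)$-hard for either cost, with measures $\mu_0,\mu_1,\nu$. For a
real function $w$ on $\{0,1\}^n$ put
$$\widehat w=\sum_{y\in\{0,1\}^n}w(y)\,\mu_{y_1}\otimes\cdots\otimes\mu_{y_n}\,.$$
Suppose that $w(D)\geq0$ for all intervals $D$ with $|D|<d$. Then there is a
measure $\rho$ with $\|\rho\|\leq\|w\|((1+\eps)^n-1)$ such that
$\widehat w(C)+\rho(C)\geq0$ for all intervals $C$ with $\cost(C)<dc$.
\end{proposition}
\begin{proof}
Take
$$\rho=\sum_y|w(y)|\Bigl(\bigotimes_i(\mu_{y_i}+\nu)-\bigotimes_i\mu_{y_i}\Bigr)\,.$$
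Let $C=C_1\times\cdots\times C_n$ have cost less than $dc$, and let
$J=\{i\mid\cost(C_i)\geq c\}$. Then $|J|<d$. In the expression
$\widehat w(C)=\sum_yw(y)\prod_i\mu_{y_i}(C_i)$, replace $\mu_{y_i}(C_i)$ by
$\mu_0(C_i)$ for every $i\notin J$. Each such factor changes by at most
$\nu(C_i)$, so the sum changes by at most $\rho(C)$. The new sum is
$$\prod_{i\notin J}\mu_0(C_i)\ \sum_{a\in\{0,1\}^J}w(D_a)\prod_{i\in J}\mu_{a_i}(C_i)\,,$$
where $D_a=\{y\mid y_i=a_i\mbox{ for }i\in J\}$. It is non-negative because
$|D_a|<d$.
\end{proof}

\begin{corollary}\label{comp}
Let $F$ be a function of $n$ variables which is $(d,\eps_0)$-hard for $|\cdot|$,
with $\eps_0\leq1$. Let $g$ be $(c,\eps)$-hard for either cost. Then, for the
latter cost, $F\circ g$ is $\bigl(dc,\ \eps_0+6((1+\eps)^n-1)\bigr)$-hard.
\end{corollary}
\begin{proof}
Let $\alpha_0,\alpha_1,\eta$ be the measures for $F$. Then $\widehat\alpha_0$ and
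$\widehat\alpha_1$ are probability measures on the two level sets of
$F\circ g$. Apply Proposition~\ref{lift} to
$w_\pm=\eta\pm(\alpha_1-\alpha_0)$, for which $\|w_\pm\|\leq3$. We obtain
$$|\widehat\alpha_1(C)-\widehat\alpha_0(C)|\leq(\widehat\eta+\rho_++\rho_-)(C)$$
whenever $\cost(C)<dc$, and $\|\widehat\eta\|\leq\eps_0$.
\end{proof}

The next theorem supplies all the hard functions we need. Given a function $h$
and a measure $\mu$ on a cube, call an interval $C$ {\em $\kappa$-mixed} if
$\mu(C)>0$ and at least two values of $h$ have conditional probability at least
$\kappa$ on $C$.

\begin{theorem}\label{threshold}
Let $0<\kappa\leq1/2$, $0<\delta<1$, $\eps>0$, $t>1$ and $\beta\geq1$. There is
an $n_0$, depending on these five numbers only, with the following property.
Let $h:\{0,1\}^m\to\{-1,0,1\}$ be monotone, let $c>0$, and let $\mu,\nu$ be
probability measures on $\{0,1\}^m$ such that
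\begin{enumerate}
\item[(a)] $\mu(h=1)=\mu(h=-1)\geq\kappa$ and $\mu\leq\beta\nu$;
\item[(b)] $\mu(C)\leq t^{\cost(C)/c-1}\,\nu(C)$ for every interval $C$ which is
 not $\kappa$-mixed.
\end{enumerate}
Then for all odd $n\geq n_0$ the monotone function
$$f(z_1,\ldots,z_n)=1\quad\Longleftrightarrow\quad h(z_1)+\cdots+h(z_n)>0$$
is $((1-\delta)nc,\eps)$-hard for the same cost.
\end{theorem}
\begin{proof}
Put $\lambda=\mu^{\otimes n}$ and $\Sigma=h(z_1)+\cdots+h(z_n)$. By (a), the
events $\Sigma=1$ and $\Sigma=-1$ have the same $\lambda$-probability $q$.

We estimate $q$ first. The number $L$ of non-zero summands in $\Sigma$ is
binomial with a parameter $s\geq2\kappa$. It is odd with probability
$(1-(1-2s)^n)/2$. As $n$ is odd, this is at least $\min(s,1/2)\geq\kappa$. Given
an odd $L$, the probability of $\Sigma=1$ is
$2^{-L}\binom{L}{(L+1)/2}\geq1/(2\sqrt L)$. Hence
\begin{equation}
q\geq\kappa/(2\sqrt n)\,. \label{q}
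\end{equation}

Let $\mu_1$ and $\mu_0$ be $\lambda$ conditioned on $\Sigma=1$ and on
$\Sigma=-1$ respectively. Consider an interval $C=C_1\times\cdots\times C_n$ of
cost less than $(1-\delta)nc$. We may assume that $\lambda(C)>0$. Then
\begin{equation}
|\mu_1(C)-\mu_0(C)|=q^{-1}\lambda(C)\,E\,,\qquad
E=\bigl|\lambda(\Sigma=1\mid C)-\lambda(\Sigma=-1\mid C)\bigr|\,. \label{diff}
\end{equation}
Let $r$ be the number of $\kappa$-mixed factors $C_i$.

{\em Case $r\geq n^{2/3}$.} Conditionally on $C$ the values $h(z_j)$ are
independent. Let $\varphi_j$ be their characteristic functions. If $h(z_j)$
takes the value $a$ with conditional probability $p_a$, then
$$|\varphi_j(\theta)|^2=1-4\sum_{a<a'}p_ap_{a'}\sin^2\frac{(a'-a)\theta}{2}\,.$$
Here $a'-a$ is $1$ or $2$, and $4\sin^2(\theta/2)\geq\sin^2\theta$. So a mixed
factor has $|\varphi_j(\theta)|^2\leq1-\kappa^2\sin^2\theta$. Fourier inversion,
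together with $2\theta/\pi\leq\sin\theta\leq\theta$ on $[0,\pi/2]$, gives
$$E\leq\frac1{2\pi}\int_{-\pi}^{\pi}2|\sin\theta|\,e^{-r\kappa^2\sin^2\theta/2}\,d\theta
\leq\frac4\pi\int_0^\infty\theta\,e^{-2r\kappa^2\theta^2/\pi^2}\,d\theta
=\frac{\pi}{r\kappa^2}\,.$$
By (\ref{q}) and (\ref{diff}),
\begin{equation}
|\mu_1(C)-\mu_0(C)|\leq2\pi\kappa^{-3}n^{-1/6}\,\lambda(C)\,. \label{case1}
\end{equation}

{\em Case $r<n^{2/3}$.} Apply $\mu\leq\beta\nu$ to the mixed factors and (b) to
the other $n-r$ factors. This gives
$$\lambda(C)\leq\beta^r\,t^{(1-\delta)n-(n-r)}\,\nu^{\otimes n}(C)\,.$$
Since $E\leq1$, we obtain
\begin{equation}
|\mu_1(C)-\mu_0(C)|\leq2\kappa^{-1}\sqrt n\,(\beta t)^{n^{2/3}}\,t^{-\delta n}\,
\nu^{\otimes n}(C)\,. \label{case2}
\end{equation}

The sum of the right-hand sides of (\ref{case1}) and (\ref{case2}) is the value
on $C$ of a measure which does not depend on $C$. The mass of this measure
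depends only on $n,\kappa,\delta,t,\beta$, and tends to $0$ as $n\to\infty$.
\end{proof}

\begin{corollary}\label{maj}
For every $\eps>0$ and all sufficiently large odd $N$, the function $\Maj_N$ is
$(0.44N,\eps)$-hard for $|\cdot|_0$.
\end{corollary}
\begin{proof}
Take $m=1$, $h(0)=-1$, $h(1)=1$, the uniform measure $\mu$, and $\nu(0)=2/5$,
$\nu(1)=3/5$. Take $\kappa=1/2$, $\beta=2$, $t=6/5$ and
$c=\ln(6/5)/\ln(3/2)>0.449$. The unmixed intervals are the two points, and (b)
holds with equality for both.
\end{proof}

Majority also reduces the error $\eps$ at almost no loss. It is essential that
the number of blocks needed for this does not depend on the inner function.

\begin{corollary}\label{amplify}
For every $\eps>0$ there is an $\ell_0$ with the following property. If $g$ is
$(c,1/500)$-hard and $\ell\geq\ell_0$ is odd, then $\Maj_\ell\circ g$ is
$(0.99\,\ell c,\eps)$-hard for the same cost.
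\end{corollary}
\begin{proof}
Let $\mu_0,\mu_1,\eta$ be the measures for $g$. Put
$$h=2g-1\,,\qquad \mu=\frac{\mu_0+\mu_1}2\,,\qquad
\nu=\frac{\mu+\eta}{1+\|\eta\|}\,.$$
Condition (a) holds with $\kappa=1/4$ and $\beta=2$. Note that
$1+\|\eta\|\leq2^{0.005}$. Let $C$ be an interval which is not $1/4$-mixed. If
$\cost(C)<c$, then $\mu(C)\leq|\mu_1(C)-\mu_0(C)|\leq\eta(C)$, and hence
$\mu(C)\leq2^{-0.995}\nu(C)$. If $\cost(C)\geq c$, we use
$\mu(C)\leq2^{0.005}\nu(C)$. In both cases
$$\mu(C)\leq2^{\cost(C)/c-0.995}\,\nu(C)\,.$$
This is (b) with $t=2^{0.995}$ and with $0.995c$ in place of $c$. Apply
Theorem~\ref{threshold} with $\delta=0.005$.
\end{proof}

\section{A Superlinear Gap}
\noindent
We first turn Example~\ref{gadget} into a monotone function whose hardness
exceeds all degrees in its resolution.

\begin{proposition}\label{base}
For all sufficiently large odd $s$ there is a monotone function $F$ of $6s$
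variables which is $(4.1s,1/1000)$-hard for $|\cdot|$ and satisfies
$b(F)\leq4s$ over every field.
\end{proposition}
\begin{proof}
Let $h$ be $-1$ on $A$, $0$ on $Q$, and $1$ outside $X$. This function is
monotone. Let $F(z_1,\ldots,z_s)=1$ if and only if $h(z_1)+\cdots+h(z_s)>0$.

The set $F^{-1}(1)$ is the disjoint union of the products
$h^{-1}(a_1)\times\cdots\times h^{-1}(a_s)$ with $\sum a_i>0$. If these are
listed in order of non-increasing $\sum a_i$, every initial union is an upper
set. This gives a filtration of $I_F$. By Propositions~\ref{b}
and~\ref{Qalg}, $b(F)\leq4s$.

Let $\omega$ be the probability measure which spreads mass $1/3$ uniformly over
each level set of $h$. With $\mu',\nu'$ from Proposition~\ref{Qcomb}, put
$$\mu=\frac{383}{384}\,\mu'+\frac1{384}\,\omega\,,\qquad
\nu=\frac87\Bigl(\nu'+\frac1{24}\,\omega\Bigr)\,.$$
Both are probability measures, since $\|\nu'\|=5/6$, and both are positive
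everywhere. Let $\kappa$ be the least weight of a point under $\mu$. Then
condition (a) of Theorem~\ref{threshold} holds for some $\beta$, and every
interval on which $h$ is not constant is $\kappa$-mixed.

If $h$ is constant on $C$, then either $C\subseteq Q$ or $\mu'(C)=0$. By
Proposition~\ref{Qcomb}(ii),
$$2^{4-|C|}\mu(C)\leq\nu'(C)+\frac{16}{384}\,\omega(C)=\frac78\,\nu(C)\,.$$
This is (b) with $c=4+\log_2(8/7)>4.19$ and $t=2^c$. Apply
Theorem~\ref{threshold} with $\delta=0.02$.
\end{proof}

\begin{theorem}\label{main}
There is a constant $\gamma>1$ such that for every sufficiently large integer
$p$ there is a squarefree monomial ideal $I$ which satisfies, over every field,
$$\pd R/I\leq p\,,\qquad \nm(I)\geq p^\gamma\,,\qquad \nm(R/I)\geq p^\gamma\,.$$
In particular, for every involutive division, every involutive basis of $I$ has
an element with at least $p^\gamma$ non-multiplicative variables.
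\end{theorem}
\begin{proof}
We fix constants in the following order. Take $s$ and $F$ from
Proposition~\ref{base}. Take $\eps>0$ with $6((1+\eps)^{6s}-1)\leq1/1000$. Take
an odd $\ell\geq\ell_0$ for this $\eps$ from Corollary~\ref{amplify}. Finally,
by Corollary~\ref{maj}, take $N$ such that $\Maj_N$ is $(1,\eps)$-hard for
$|\cdot|_0$. Define
$$g_0=\Maj_N\,,\qquad g_{k+1}=\Maj_\ell\circ F\circ g_k\,.$$

Suppose that $g_k$ is $(c,\eps)$-hard for $|\cdot|_0$. By Corollary~\ref{comp},
$F\circ g_k$ is $(4.1sc,1/500)$-hard. By Corollary~\ref{amplify}, $g_{k+1}$ is
$(4.05\,s\ell c,\eps)$-hard. Induction and Proposition~\ref{lower} therefore give
$$\nm(I_{g_k})\geq(4.05\,s\ell)^k\,,\qquad \nm(R/I_{g_k})\geq(4.05\,s\ell)^k\,.$$
On the other hand, Propositions~\ref{b} and~\ref{bcomp} give
$$\pd R/I_{g_k}\leq b(g_k)\leq N(4s\ell)^k\,.$$

Put $\gamma_0=\ln(4.05\,s\ell)/\ln(4s\ell)>1$, and choose $1<\gamma<\gamma_0$.
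Given $p\geq N$, take the largest $k$ with $N(4s\ell)^k\leq p$. Then
$(4.05\,s\ell)^k\geq(p/(4s\ell N))^{\gamma_0}$, and this is at least $p^\gamma$
for large $p$.
\end{proof}

\begin{corollary}
The differences $\depth I-\sdepth I$ and $\depth R/I-\sdepth R/I$ can both be at
least a fixed positive fraction of the number $n$ of variables, for arbitrarily
large $n$. In particular, (\ref{K}) is false.
\end{corollary}
\begin{proof}
Fix $k$ with $0.99(4.05\,s\ell)^k>b(g_k)$, and consider $f=\Maj_r\circ g_k$ for
large odd $r$. The number of variables is proportional to $r$. Both projective
dimensions are at most $r\,b(g_k)$. By Corollary~\ref{amplify}, both values of
$\nm$ are at least $0.99\,r(4.05\,s\ell)^k$.
\end{proof}

\begin{corollary}
For every large $p$ there is a squarefree monomial ideal $J$ of codimension $p$
such that $R/J$ is Cohen--Macaulay over every field and $\nm(R/J)\geq p^\gamma$.
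\end{corollary}
\begin{proof}
Write the ring of Theorem~\ref{main} as $R/I=M(\Gamma)$, where $\Gamma$ is a
complex. Its depth is at least $n-p$. By the description of depth in terms of
skeleta~\cite[Sect.5.1]{BH}, the faces of $\Gamma$ with at most $n-p$ elements
form a Cohen--Macaulay complex $\Gamma'$. Put $R/J=M(\Gamma')$. Any partition of
$\Gamma'$ extends to one of $\Gamma$ by one-point intervals $C$ with $|C|_0<p$.
Hence $p^\gamma\leq\max(\nm(R/J),p)$.
\end{proof}

A complex is {\em $p$-Leray} if its induced subcomplexes have no reduced homology
in degrees $p$ and higher. It is {\em $d$-collapsible} if it can be deleted
entirely by repeatedly removing an interval $[\sigma,\tau]$, where
$|\sigma|\leq d$ and $\tau$ is the only facet containing $\sigma$.

\begin{corollary}
For every large $p$ there is a complex which is $p$-Leray over every field and is
not $d$-collapsible for any $d<p^\gamma$.
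\end{corollary}
\begin{proof}
Write the ideal of Theorem~\ref{main} as $I=I(\Delta^*)$. By Hochster's formula,
the least $p'$ for which $\Delta$ is $p'$-Leray is the regularity of
$M(\Delta)$. By Terai's theorem this equals $\pd I$; for both results
see~\cite[Chap.5]{MS}. A $d$-collapse partitions $\Delta$ into intervals with
bottoms of size at most $d$, so $d\geq\nm(I)$.
\end{proof}

\section{Ideals and Their Quotients}
\noindent
The lower bound of Theorem~\ref{main} is the same for $I$ and $R/I$. To separate
the two we apply Proposition~\ref{lift} to one level set only.

\begin{example}\label{graph}{\em Let $\Gamma$ be the complex whose faces are the
empty set, the vertices $1,\ldots,6$, and the edges $13,14,23,24,34$. The
vertices $5$ and $6$ are isolated.

The $52$ non-faces of $\Gamma$ can be partitioned into two-point intervals. First
take
$$[12,123],\quad[124,1234],\quad[134,1345],\quad[234,2346]\,.$$
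These cover all non-faces inside $1234$. The remaining non-faces which contain
$5$ but not $6$ form a four-dimensional cube from which two points of opposite
parity, $5$ and $1345$, have been removed. Those two points cut a Hamiltonian
cycle of the cube into paths with an even number of vertices, so the rest can be
paired along edges. The same argument applies to the non-faces containing $6$
but not $5$. Those containing both form a whole four-dimensional cube.}
\end{example}

\begin{theorem}
For every sufficiently large odd $N$ there is a squarefree monomial ideal $I$ in
$n=6N$ variables with
$$\sdepth R/I\geq\sdepth I+n/50\,.$$
\end{theorem}
\begin{proof}
Let $G$ be the monotone function with $G^{-1}(1)=\Gamma^*$, let
$f=G\circ\Maj_N$, and put $I=I_f$.

Read the variables of $\Maj_N$ in order until $(N+1)/2$ equal values have
appeared. This partitions each level set of $\Maj_N$ into intervals $C$ with
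$|C|_0\leq(N+1)/2$. By Example~\ref{graph}, $G^{-1}(0)$ is a disjoint union of
intervals which fix five coordinates. The preimage of each is a product of five
level sets of $\Maj_N$ and one whole cube. Hence
\begin{equation}
\nm(R/I)\leq5(N+1)/2\,. \label{up}
\end{equation}

Define $w$ on $\{0,1\}^6$ to be $1$ at $[6]$, to be $-1$ at $[6]\setminus\{5\}$
and at $[6]\setminus\{6\}$, to be $2$ on $G^{-1}(0)$, and to be $0$ elsewhere. We
claim that $w(D)\geq0$ for every interval with $|D|<6$. This is clear if $D$
meets $G^{-1}(0)$ or contains no point of negative weight. Otherwise $D^*$ is an
interval in $\Gamma$ which has at least two elements and contains an isolated
vertex. Then $D^*$ is $[\emptyset,5]$ or $[\emptyset,6]$, and $w(D)=0$.

Choose $\eps$ with $\|w\|((1+\eps)^6-1)<1$. For large $N$, Corollary~\ref{maj} and
Proposition~\ref{lift} give a measure $\rho$ with $\|\rho\|<1$ such that
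$\widehat w(C)+\rho(C)\geq0$ whenever $|C|_0<6\cdot0.44N$. But
$$\widehat w(f^{-1}(1))=w(\Gamma^*)=-1\,.$$
So $f^{-1}(1)$ has no partition into such intervals, and $\nm(I)\geq2.64N$.
Together with (\ref{up}) this gives $\nm(I)-\nm(R/I)\geq0.14N-2.5$, which exceeds
$n/50$ for large $N$.
\end{proof}

\section{A Splitting Algorithm}
\noindent
We finish with an upper bound for arbitrary monomial ideals. The algorithm
splits along one variable at a time, as Janet does, but chooses the variable anew
in each branch. A similar count of zero answers is used for decision trees
in~\cite{KLMY}.

\begin{tabbing}
\hspace{1cm}\=\hspace{0.6cm}\=\kill
\>Algorithm {\bf Split:}\\[1mm]
\>{\bf Input:} a set $Z$ of variables and a monomial ideal $I\subseteq K[Z]$\\
\>{\bf Output:} a cone decomposition of $K[Z]$, each cone inside or outside $I$\\
\>{\bf begin}\\
\>\>{\bf if} $I=0$ or $I=K[Z]$ {\bf then return} $\{K[Z]\}$\\
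\>\>{\bf choose} $x\in Z$ dividing the most minimal generators of $I$\\
\>\>$D_0:={\bf Split}(Z\setminus\{x\},\ I\cap K[Z\setminus\{x\}])$\\
\>\>$D_1:={\bf Split}(Z,\ I:x)$\\
\>\>{\bf return} $D_0\cup xD_1$\\
\>{\bf end}
\end{tabbing}

\noindent
{\em Correctness} follows from $K[Z]=K[Z\setminus\{x\}]\oplus xK[Z]$.
{\em Termination} holds because the sum of the degrees of the minimal generators
decreases in both calls.

\begin{proposition}\label{upper}
Let $I$ be a proper monomial ideal with $m\geq1$ minimal generators, and let
$\pd R/I=p$. Then $\nm(I)$ and $\nm(R/I)$ are at most $1+p\ln m$.
\end{proposition}
\begin{proof}
The associated primes of $R/I$ have height at most $p$. So $I$ is an intersection
of ideals, each generated by powers of at most $p$ variables. Both recursive
calls preserve this property. Hence, in a call which does not return at once,
some set of at most $p$ variables meets the support of every generator. The
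chosen variable then divides at least the fraction $1/p$ of the generators.

A non-multiplicative variable arises only on passing to $D_0$. This multiplies
the number of generators by at most $1-1/p\leq e^{-1/p}$, while passing to $D_1$
does not increase that number. Along any branch, at least one generator remains
before the last passage to $D_0$. So there are at most $1+p\ln m$ such passages.
\end{proof}

\section{Conclusion}
\noindent
The change of coordinates required by Pommaret division cannot be traded for a
better choice of division. In fixed coordinates, the least possible number of
non-multiplicative variables exceeds the projective dimension already when the
latter is two, and it is not bounded by any linear function of it. The
obstruction applies to all cone decompositions, so it persists if the axioms
of~\cite{GB} are weakened.

The exponent $\gamma$ given by our proof is very close to $1$, and we have not
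tried to optimize it. We do not know whether $\nm(I)$ is bounded by any function
of $\pd I$ alone. By Proposition~\ref{upper}, at fixed projective dimension it
can grow at most logarithmically with the number of generators.

\end{document}
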